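# Comparison of nerves by cones: Dedekind cubes and finite monoids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the type-theoretic model structure on Dedekind cubical sets (cartesian cubes with both connections) presents the homotopy theory of spaces. It coincides with the test model structure, and triangulation is a Quillen equivalence. The proof covers an arbitrary cubical set by its cones and uses no Reedy structure. We give two applications: a fibrewise criterion for contractibility, and a De Morgan interval whose fibrations present spaces. The same cones also prove Fiedorowicz's conjecture that every finite simply connected complex is homotopy equivalent to the classifying space of a finite monoid.

## Introduction

Cubical type theory [CCHM] is interpreted in presheaves on a category of cubes. Sattler [Sa1] showed that the types of this interpretation give the fibrations of a Quillen model structure, called *type-theoretic*. Grothendieck's theory of test categories equips the same presheaves with a *test* model structure, which presents the homotopy theory of spaces [Ci, BM]. One would like the two to agree, so that the interpretation speaks about spaces. Whether they do depends on the cubes.

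(a) For De Morgan cubes, and for cartesian cubes without connections, they do not, by examples of Buchholtz and Sattler (see [ACCRS, CS1]). In the cartesian case one obtains spaces by changing the notion of fibration [ACCRS].

(b) For cartesian cubes with one connection they do, by a theorem of Cavallo and Sattler [CS1].

(c) For cartesian cubes with both connections, the question has to our knowledge remained open.

The cubes in (c) are the *Dedekind cubes*. They form the category $\square$ of the posets $[1]^n$ and all monotone maps. Sattler [Sa2] and Streicher–Weinberger [SW] embedded simplicial sets into $\widehat\square$, and the latter reformulated the question in terms of the resulting adjoint functors. Cavallo and Sattler showed that their method for (b), which rests on Reedy-type cell decompositions, cannot be applied to $\square$.

Our main result settles case (c).

**Theorem.** *A morphism of Dedekind cubical sets is a type-theoretic weak equivalence if and only if its triangulation is a weak homotopy equivalence. Triangulation is a Quillen equivalence from the type-theoretic model structure to the Kan–Quillen model structure.*

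**Corollary.** *The type-theoretic and test model structures on Dedekind cubical sets coincide.*

We prove this for a class of sites that we call *conical*. The class also contains the site corresponding to one connection.

The method comes from the comparison of $n$-categorical nerves by Ara and Maltsiniotis [AM, §§2–3]. They probe an $\infty$-category with a quotient of a tensor product, in which the ends of cylinders are collapsed. The object so obtained splits as a sum indexed by vertices. They then compare it with the nerve by means of explicit deformation retractions and the bisimplicial lemma.

We probe a cubical set $X$ with the cylinder $K\times[1]$, one end of which is collapsed. This gives a presheaf $DX$ over $X$, a version of Illusie's décalage [Il]. It splits as a sum indexed by the vertices of $X$, and each summand retracts onto a point. The bisimplicial lemma, however, is not available: that a levelwise resolution of $X$ is a type-theoretic weak equivalence is essentially what has to be proved.

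We replace it by the following observation. The map $DX\to X$ has a levelwise section which is natural for the maps preserving least elements, and every other map factors through a smaller poset. If we filter $X$ by the size of the posets needed to generate it, the section therefore becomes natural on each layer. An induction on the layers then builds $X$ from points.

We give two applications. A fibration is trivial as soon as its fibres over the vertices are contractible. Moreover, the model structure can be defined by an interval having both connections and a reversal, as the type theory of [CCHM] requires.

Cones also settle a question of a different kind. McDuff [McD] proved that every connected space has the weak homotopy type of the classifying space of a discrete monoid. Fiedorowicz [Fi] found a monoid with five elements whose classifying space is a $2$-sphere up to homotopy, and conjectured that finite monoids realize all finite simply connected complexes. Steinberg [St] and Sweeney have since exhibited finite monoids with a variety of homology groups, but we know of no earlier proof of the conjecture. Combining cones with the comparison argument of [AM, Proposition 4.13], we obtain:

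**Theorem.** *A finite CW complex is homotopy equivalent to the classifying space of a finite monoid if and only if it is simply connected. The monoid can then be chosen aperiodic.*

**Organization of the paper.** Section 1 introduces conical categories and their model structures. Section 2 studies the presheaf of cones. Section 3 contains the main step, the description of the layers of the rank filtration. Section 4 compares cubical and simplicial sets, and Section 5 gives the two applications. Section 6, which depends only on Sections 1 and 2, treats finite monoids.

**Notation and terminology.** We work classically, with the axiom of choice. We write $[n]=\{0<\dots<n\}$, and $\Delta$ for the simplex category. For an essentially small category $A$, we write $\widehat A$ for its category of presheaves, and we identify objects of $A$ with representable presheaves. The category of elements of $X$ is $A/X$. If $x\in X(L)$ and $g\colon K\to L$, the restriction of $x$ along $g$ is written $xg$.

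A functor is a *Thomason equivalence* if its nerve is a weak homotopy equivalence. A category is *aspherical* if its nerve is weakly contractible. A functor $u\colon A\to B$ is *aspherical* if every comma category $A/b$ is. We use three classical facts, all recalled in [AM, §4].

- (T1) An aspherical functor is a Thomason equivalence (Quillen's Theorem A).
- (T2) If $u\colon A\to B$ is aspherical, then $A/u^*X\to B/X$ is a Thomason equivalence for every presheaf $X$ on $B$ (Grothendieck).
- (T3) A simplicial set $F$ is naturally weakly equivalent to the nerve of $\Delta/F$.

By the *gluing lemmas* we mean the following standard facts [Hi, §15.10]. In a model category whose objects are all cofibrant, pushouts along cofibrations and colimits of sequences of cofibrations are invariant under objectwise weak equivalences.

## 1. Conical categories

**1.1.** By a *poset* we mean a finite poset with a least element $\bot$. Maps are monotone and need not preserve $\bot$.

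The *cone* $K^\lhd$ is obtained by adjoining to $K$ a new least element $*$. It is the quotient of $K\times[1]$ in which $K\times\{0\}$ is collapsed. A map $f$ extends to a map $f^\lhd$ fixing $*$. We shall use:

- the inclusion $\iota\colon K\to K^\lhd$;
- the retraction $\pi\colon K^\lhd\to K$, which sends $*$ to $\bot$;
- for $t\colon K\to[1]$, the map $h_t\colon K^\lhd\to K^\lhd$, which fixes the $k\in K$ with $t(k)=1$ and sends all other elements to $*$.

For $f\colon K'\to K$ we have
$$\pi\iota=1,\qquad f^\lhd\iota=\iota f,\qquad h_tf^\lhd=f^\lhd h_{tf},\tag{1.1.1}$$
$$\pi f^\lhd=f\pi\quad\text{if } f(\bot)=\bot.\tag{1.1.2}$$

For $g\colon K\to L$ and $t\colon K\to[1]$, put $g_t=\pi g^\lhd h_t\iota\colon K\to L$. This map agrees with $g$ where $t=1$, and takes the value $\bot$ elsewhere. Evaluating on $*$ and on $K$ gives
$$\pi g^\lhd h_t=\pi(g_t)^\lhd.\tag{1.1.3}$$

**1.2.** A *conical category* is a subcategory $A$ of the category of posets, closed under isomorphisms, with the following properties.

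(a) It contains $\Delta$, as well as every constant map between two of its objects.

(b) If $f\colon K\to L$ and $t\colon K\to[1]$ are in $A$, then so are $f^\lhd$ and the maps $\iota$, $\pi$, $h_t$ attached to $K$.

(c) If $f\colon K\to L$ is in $A$, then so are both factors of
$$K\longrightarrow L_{\ge f(\bot)}\hookrightarrow L.$$

In particular, $[0]$ is terminal in $A$, and the inclusion $i\colon\Delta\to A$ is fully faithful.

**Examples 1.3.** The following categories are conical:

- $\Delta$;
- the category $\mathcal L$ of nonempty finite lattices and monotone maps;
- the category of all posets in the sense of 1.1;
- the category of nonempty finite distributive lattices and maps preserving binary meets.

For the last one, note that $h_t$ preserves binary meets when $t$ does. Up to reversing orders, this is the idempotent completion of the cube category with one connection studied in [CS1].

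**1.4.** Every $K$ in $\mathcal L$ is a retract of a cube. Indeed, the map $k\mapsto K_{\le k}$ from $K$ to its power set has the supremum map as a retraction. Hence restriction $\widehat{\mathcal L}\to\widehat\square$ is an equivalence of categories, as observed in [Sa2].

The functor $i^*\colon\widehat{\mathcal L}\to\widehat\Delta$ preserves colimits and sends a cube to its nerve. Under this equivalence it is therefore the triangulation functor.

**1.5.** Let $A$ be conical, and let $\mathbb I$ be the presheaf represented by $[1]$. Its two endpoints are disjoint. Homotopies in $\widehat A$ are taken with respect to the cylinder $\mathbb I\times X$. An *open box* is an inclusion
$$(\mathbb I\times U)\cup(\{\varepsilon\}\times V)\hookrightarrow\mathbb I\times V,$$
where $U\hookrightarrow V$ is a monomorphism and $\varepsilon\in\{0,1\}$. The *anodyne extensions* form the saturated class generated by the open boxes.

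By a theorem of Cisinski [Ci, Théorème 1.3.22], there is a model structure on $\widehat A$ with the following properties.

- The cofibrations are the monomorphisms.
- The fibrant objects are those having the extension property for open boxes.
- Anodyne extensions are weak equivalences, and every object has a functorial anodyne map to a fibrant one.

All objects are cofibrant and $\mathbb I\times X$ is a cylinder object. Hence homotopy equivalences are weak equivalences, and the converse holds between fibrant objects.

We always equip $\widehat A$ with this structure. For $A=\mathcal L$ it is the type-theoretic model structure on Dedekind cubical sets. In that case its fibrations are exactly the maps with the right lifting property for open boxes [Sa1, SW].

## 2. A quotient of the cylinder

In Sections 2 to 4 we fix a conical category $A$.

**Lemma 2.1.** *Every representable presheaf is homotopy equivalent to the terminal presheaf.*

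*Proof.* For $L$ in $A$, the formula $(t,g)\mapsto g_t$ defines a morphism $\mathbb I\times L\to L$. It is a homotopy from the constant map $\bot$ to the identity. ∎

**2.2.** For a presheaf $X$, the *presheaf of cones* $DX$ is given by
$$DX(K)=X(K^\lhd),\qquad y\cdot g=yg^\lhd.$$
The dot denotes restriction in $DX$.

Write $X_0$ for the constant presheaf with value $X([0])$. There are three morphisms:

- the *base* $d\colon DX\to X$, given by $d(y)=y\iota$;
- the *apex* $v\colon DX\to X_0$, given by restriction to $*$;
- the section $s\colon X_0\to DX$ of $v$, given by restriction along $K^\lhd\to[0]$.

For $x\in X(K)$, put
$$c(x)=x\pi\in DX(K).$$
Then $dc(x)=x$. The maps $c$ do not in general form a morphism of presheaves. However, (1.1.2) gives
$$c(xg)=c(x)\cdot g\quad\text{if } g(\bot)=\bot.\tag{2.2.1}$$

For $n\ge1$, let $D_nX\subset DX$ be the subpresheaf generated by the elements $c(x)$ with $x\in X(L)$ and $|L|\le n$. Here $|L|$ is the cardinality of $L$. Taking $L=[0]$ shows that $D_nX$ contains the image of $s$.

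**Proposition 2.3.** *The apex morphisms $DX\to X_0$ and $D_nX\to X_0$ are homotopy equivalences.*

*Proof.* Put $H(t,y)=yh_t$. By the last identity in (1.1.1), this defines a morphism $H\colon\mathbb I\times DX\to DX$. For $t=1$ it is the identity. For $t=0$ it is $sv$, since $h_0$ is constant with value $*$. As $vs=1$, this proves the first assertion.

By (1.1.3), we have
$$H(t,c(x)\cdot g)=x\pi g^\lhd h_t=x\pi(g_t)^\lhd=c(x)\cdot g_t.$$
Thus $H$ restricts to $D_nX$, which proves the second assertion. ∎

## 3. The filtration by rank

**3.1.** For $n\ge0$, let $\operatorname{sk}_nX\subset X$ be the subpresheaf of the elements $xg$ with $x\in X(L)$ and $|L|\le n$. Then $\operatorname{sk}_0X$ is empty, and $X$ is the increasing union of the $\operatorname{sk}_nX$.

We say that $X$ has *rank at most $n$* if $X=\operatorname{sk}_nX$. The presheaf $\operatorname{sk}_nX$ always has rank at most $n$, and every morphism $X\to X'$ sends $\operatorname{sk}_nX$ into $\operatorname{sk}_nX'$.

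**Lemma 3.2.** *Let $n\ge 1$ and $0\le m\le n$. If $x\in(\operatorname{sk}_mX)(K)$, then $c(x)$ belongs to $\operatorname{sk}_m(D_nX)$.*

*Proof.* Write $x=x'g$ with $x'\in X(L)$ and $|L|\le m$. By 1.2(c) we may replace $L$ by $L_{\ge g(\bot)}$, and so assume that $g(\bot)=\bot$. Then $c(x)=c(x')\cdot g$ by (2.2.1), and $c(x')\in D_nX(L)$. ∎

**Lemma 3.3.** *Let $y\in D_nX(K)$. Then $y=c(dy)$ or $y\in\operatorname{sk}_{n-1}(D_nX)$.*

*Proof.* Write $y=c(x)\cdot g$ with $x\in X(L)$ and $|L|\le n$. Then $dy=xg$.

If $g(\bot)=\bot$, then $y=c(xg)=c(dy)$ by (2.2.1).

Otherwise $g$ factors in $A$ through $L_{\ge g(\bot)}$. This poset does not contain the least element of $L$, so it has at most $n-1$ elements. Thus $y$ is a restriction of an element of $D_nX(L_{\ge g(\bot)})$, and lies in $\operatorname{sk}_{n-1}(D_nX)$. ∎

**Proposition 3.4.** *If $X$ has rank at most $n$, with $n\ge1$, then the square*
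$$\begin{array}{ccc}
\operatorname{sk}_{n-1}(D_nX)&\hookrightarrow&D_nX\\
\big\downarrow&&\big\downarrow{\scriptstyle d}\\
\operatorname{sk}_{n-1}X&\hookrightarrow&X
\end{array}$$
*is a pushout.*

*Proof.* Evaluate at an object $K$. The horizontal maps are injective, so it suffices to show that $d$ induces a bijection between their complements.

Let $y\in D_nX(K)$ lie outside $\operatorname{sk}_{n-1}(D_nX)$. By Lemma 3.3, $y=c(dy)$. If $dy$ were in $\operatorname{sk}_{n-1}X$, Lemma 3.2 would put $y$ in $\operatorname{sk}_{n-1}(D_nX)$. Thus $d$ sends the first complement into the second. It does so injectively, because $y=c(dy)$.

Now let $x\in X(K)$ lie outside $\operatorname{sk}_{n-1}X$. Since $X$ has rank at most $n$, Lemma 3.2 gives $c(x)\in D_nX(K)$. This element has base $x$, so it lies outside $\operatorname{sk}_{n-1}(D_nX)$. This proves surjectivity. ∎

**Remark 3.5.** We have not required an element of $X$ to be a degeneracy of a nondegenerate element in an essentially unique way. Nor do we describe the layer of rank $n$ as a union of cells. It is attached all at once, along a presheaf of smaller rank.

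## 4. Comparison of cubical sets and simplicial sets

The inclusion $i\colon\Delta\to A$ induces adjunctions $i_!\dashv i^*\dashv i_*$. We equip $\widehat\Delta$ with the Kan–Quillen model structure. For $A=\mathcal L$, the next two lemmas are known [Sa2, SW]. We include proofs for the general case.

**Lemma 4.1.** *The functor $i^*$ preserves colimits, monomorphisms and weak equivalences.*

*Proof.* It preserves limits and colimits, and $i^*\mathbb I=\Delta^1$. It therefore sends anodyne extensions to simplicial anodyne extensions, and homotopy equivalences to simplicial homotopy equivalences.

Let $f$ be a weak equivalence. The functorial anodyne replacement of 1.5 turns $f$ into a weak equivalence between fibrant objects, hence into a homotopy equivalence. By two-out-of-three, $i^*f$ is a weak equivalence. ∎

**Lemma 4.2.** *The functor $i_!$ preserves colimits, monomorphisms and weak equivalences.*

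*Proof.* It is a left adjoint. To see that it preserves monomorphisms, it suffices to treat $\partial\Delta^n\to\Delta^n$. We have
$$(i_!\partial\Delta^n)(K)=\operatorname{colim}_S\operatorname{Hom}_A(K,S),$$
where $S$ runs over the nonempty proper subsets of $[n]$. A nonempty subset of a chain is a retract of it in $\Delta$. Hence a map of $A$ with values in a chain factors in $A$, uniquely, through its image. The colimit is therefore the set of nonsurjective maps in $\operatorname{Hom}_A(K,[n])$, as required.

For a nonempty proper subset $J\subset[n]$, let $\Lambda^J$ be the union of the faces $\partial_j\Delta^n$ with $j\in J$. We show that $i_!\Lambda^J$ is weakly contractible, by induction on $n$ and then on $|J|$.

For $|J|=1$, this is Lemma 2.1. Otherwise write $J=J'\sqcup\{j\}$. The intersection $\Lambda^{J'}\cap\partial_j\Delta^n$ is the union of a nonempty proper set of faces of $\partial_j\Delta^n$. By induction and Lemma 2.1, $i_!$ sends its inclusion into $\partial_j\Delta^n$ to a trivial cofibration. The map $i_!\Lambda^{J'}\to i_!\Lambda^J$ is a pushout of that one, which completes the induction.

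In particular, $i_!$ sends horn inclusions to trivial cofibrations, so it is a left Quillen functor. Since all simplicial sets are cofibrant, it preserves weak equivalences. ∎

**Theorem 4.3.** *For every presheaf $X$ on a conical category, the counit $i_!i^*X\to X$ is a weak equivalence.*

*Proof.* Call $X$ *good* if the assertion holds for $X$. By Lemmas 4.1 and 4.2, the functor $i_!i^*$ preserves colimits, monomorphisms and weak equivalences. So an object weakly equivalent to a good one is good. By the gluing lemmas, good objects are also stable under pushouts along monomorphisms and under unions of increasing sequences.

Constant presheaves are good, since they are sums of copies of $[0]$ and their counit is an isomorphism. By Proposition 2.3, the presheaf $D_nX$ is therefore good for every $X$ and every $n\ge1$.

We show by induction on $n$ that all presheaves of rank at most $n$ are good. For $n=0$ there is only the empty presheaf. Let $X$ have rank at most $n$, with $n\ge1$. In the square of Proposition 3.4, the two objects on the left have rank at most $n-1$, so they are good. The object $D_nX$ is good, and the top map is a monomorphism. Hence $X$ is good.

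Finally, an arbitrary $X$ is the union of the good objects $\operatorname{sk}_nX$. ∎

**Theorem 4.4.** *Let $A$ be a conical category. For a morphism $f\colon X\to Y$ of $\widehat A$, the following conditions are equivalent:*

(a) *$f$ is a weak equivalence;*

(b) *$i^*f$ is a weak homotopy equivalence;*

(c) *$A/X\to A/Y$ is a Thomason equivalence.*

*Moreover, both $i_!\dashv i^*$ and $i^*\dashv i_*$ are Quillen equivalences.*

*Proof.* Lemma 4.1 shows that (a) implies (b). If (b) holds, then $i_!i^*f$ is a weak equivalence by Lemma 4.2, and Theorem 4.3 gives (a).

For $K$ in $A$, the comma category $\Delta/K$ is the category of elements of $i^*K$. This simplicial set is contractible by Lemma 2.1, so $i$ is aspherical by (T3). The equivalence of (b) and (c) now follows from (T2) and (T3).

Both $i_!$ and $i^*$ are left Quillen functors preserving all weak equivalences. The unit $1\to i^*i_!$ is an isomorphism because $i$ is fully faithful, and the counit is a weak equivalence by Theorem 4.3. The two functors therefore induce inverse equivalences of homotopy categories. ∎

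**Corollary 4.5.** *Triangulation detects the weak equivalences of the type-theoretic model structure on $\widehat\square$, and is a Quillen equivalence. This model structure coincides with the test model structure.*

*Proof.* The first assertion is Theorem 4.4 for $A=\mathcal L$, by 1.4.

The test model structure has the monomorphisms as cofibrations. Its weak equivalences are the maps inducing Thomason equivalences $\square/X\to\square/Y$. The inclusion $\square\to\mathcal L$ is aspherical: each $K$ is a retract of a cube, so $\square/K$ is a retract of a category with a terminal object. By (T2), the test weak equivalences are thus those of condition 4.4(c). ∎

## 5. Two applications

In this section we identify $\widehat\square$ with $\widehat{\mathcal L}$.

**Corollary 5.1.** *For a fibration $p\colon X\to Y$ of Dedekind cubical sets, the following conditions are equivalent:*

(a) *$p$ has the right lifting property for all monomorphisms;*

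(b) *$p$ has the right lifting property for the maps $i_!\partial\Delta^n\to i_!\Delta^n$;*

(c) *the fibre of $p$ over each vertex of $Y$ is homotopy equivalent to a point.*

*Proof.* By Lemma 4.2, $i^*p$ is a Kan fibration. We show that each condition says that it is a trivial one. For (a), this is Theorem 4.4. For (b), it holds by adjunction.

For (c), note that the fibres of $p$ are fibrant and that $i^*$ sends them to the fibres of $i^*p$. By Theorem 4.4, condition (c) says that the latter are weakly contractible. ∎

**5.2.** The interval of [CCHM] is a De Morgan algebra, whereas $\mathbb I$ has no reversal. Put $\mathbb J=\mathbb I\times\mathbb I$, with
$$0_{\mathbb J}=(0,1),\qquad 1_{\mathbb J}=(1,0),\qquad \neg(x,y)=(y,x),$$
$$(x,y)\wedge(x',y')=(x\wedge x',\,y\vee y'),\qquad (x,y)\vee(x',y')=(x\vee x',\,y\wedge y').$$
This is a representable De Morgan algebra in $\widehat\square$ with disjoint endpoints. The construction is classical in lattice theory. Its use for adding a reversal to an interval is due, as far as we know, to Cavallo and Sattler [CS2].

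**Corollary 5.3.** *The open boxes formed with $\mathbb J$ generate the same saturated class as those formed with $\mathbb I$. They therefore define a model structure Quillen equivalent to simplicial sets.*

*Proof.* The inclusion $\{\varepsilon\}\to\mathbb I$ is a retract of $\{\varepsilon_{\mathbb J}\}\to\mathbb J$, by means of $x\mapsto(x,1-\varepsilon)$ and the first projection. Each $\mathbb I$-open box is therefore a retract of a $\mathbb J$-open box.

Conversely, $\{\varepsilon_{\mathbb J}\}\to\mathbb J$ is the composite
$$\{\varepsilon\}\times\{1-\varepsilon\}\longrightarrow\mathbb I\times\{1-\varepsilon\}\longrightarrow\mathbb I\times\mathbb I$$
of two $\mathbb I$-open boxes. The pushout-product of an $\mathbb I$-open box with a monomorphism is again an $\mathbb I$-open box. Hence every $\mathbb J$-open box is anodyne. The last assertion follows from Corollary 4.5. ∎

**Remark 5.4.** The constructions of [OP, LOPS] interpret cubical type theory in a presheaf category equipped with such an interval, types being maps with lifts against its open boxes. Applied to $\mathbb J$, they interpret the De Morgan theory in a model category that presents spaces. This does not conflict with the counterexamples recalled in the introduction, which concern presheaves on De Morgan cubes.

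## 6. Comparison of a simplicial set and a finite monoid

A simplicial set is *finite* if it has finitely many nondegenerate simplices. It is *$1$-reduced* if it has one vertex and no nondegenerate edge. A finite monoid is *aperiodic* if each element $m$ satisfies $m^{r+1}=m^r$ for large $r$. We begin with two standard lemmas.

**Lemma 6.1.** *Every finite simply connected complex has the homotopy type of a finite $1$-reduced simplicial set.*

*Proof.* Start with a finite simplicial model $Z$, with $1$-skeleton $Z^1$. The quotient $Z'=Z/Z^1$ is $1$-reduced. It has the same homology as $Z$ except in degree $2$, where there is an exact sequence
$$0\to H_2(Z)\to H_2(Z')\to H_1(Z^1)\to0.$$
Choose $\alpha_1,\dots,\alpha_r\in H_2(Z')$ lifting a basis of the free abelian group $H_1(Z^1)$.

In a $1$-reduced simplicial set, every $2$-simplex is a normalized cycle, and any three $2$-simplices $\sigma_1,\sigma_2,\sigma_3$ form a horn $\Lambda^3_0$. Freely filling this horn adds a $2$-simplex homologous to $\sigma_1-\sigma_2+\sigma_3$. It adds no vertex or edge and does not change the homotopy type. After finitely many fillings, each $\alpha_j$ is therefore represented by a single $2$-simplex.

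For each $j$, attach a $3$-simplex having this $2$-simplex as one face and three degenerate faces. The result $Y$ is finite and $1$-reduced. Since the $\alpha_j$ form a basis of a complement of $H_2(Z)$, the map $Z\to Y$ is a homology isomorphism. Both spaces are simply connected, so it is a weak equivalence. ∎

**Lemma 6.2.** *Let $\Delta_{\le N}$ be the full subcategory of $\Delta$ on $[0],\dots,[N]$. If $F$ has dimension at most $N$, then $\Delta_{\le N}/F\to\Delta/F$ is a Thomason equivalence.*

*Proof.* The nerves of both categories, viewed as functors of $F$, preserve colimits and monomorphisms. For $F=\Delta^k$ with $k\le N$, both categories have a terminal object. Conclude by induction on the skeleta of $F$, using the gluing lemmas. ∎

**6.3.** Let $Y$ be finite and $1$-reduced, of dimension $N$. Apply 2.2 with $A=\Delta$, and put $P=DY$, so that $P_k=Y_{k+1}$. We regard $P$ as lying over $Y$ by means of $d$. It has the following properties.

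- It is contractible, by Proposition 2.3, since $Y$ has one vertex.
- It has one vertex, since $Y_1$ is a singleton.
- Every simplex $\sigma$ of $Y$ lifts to it, as $c(\sigma)$.
- It is finite, of dimension at most $N$.

For the last point, let $k>N$. An element of $Y_{k+1}$ factors through a map $[k+1]\to[l]$ with $l\le N$. This map is not injective on $\{1,\dots,k+1\}$, so the element is degenerate in $P$.

A *$P$-object* is a simplicial set $F$ over $Y$ together with, for each vertex $w$ of $F$, a map $P\to F$ over $Y$ sending the vertex of $P$ to $w$. Morphisms of $P$-objects are maps over $Y$ compatible with these data.

For a simplicial set $F$ over $Y$, let $TF$ be obtained by attaching a copy of $P$ at each vertex of $F$. This creates no new vertices, so $TF$ is a $P$-object, and it is the free $P$-object on $F$. The inclusion $F\to TF$ is a weak equivalence.

**6.4.** Let $B=\Delta_{\le N}/Y$, a finite category. For $\sigma$ in $B$, write $\Delta^\sigma$ for the corresponding standard simplex over $Y$. Let $W$ be the wedge of all the $\Delta^\sigma$ at their initial vertices, and put $E=TW$. The simplicial sets $T\Delta^\sigma$ and $E$ are finite, weakly contractible, and of dimension at most $N$.

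Each $T\Delta^\sigma$ is a retract of $E$ as a $P$-object. To define the retraction, it suffices to give a map $W\to T\Delta^\sigma$ over $Y$. On the summand $\Delta^\sigma$, take the inclusion. Send every other summand $\Delta^\tau$, by $c(\tau)$, to the copy of $P$ attached at the initial vertex. These maps agree at the wedge point.

Let $M$ consist of the identity of $E$ and of the endomorphisms of the $P$-object $E$ that factor through some $T\Delta^\sigma$. It is a finite monoid.

**Proposition 6.5.** *The monoid $M$ is aperiodic, and its classifying space is homotopy equivalent to $|Y|$.*

*Proof.* Let $\mathcal C$ be the category with objects the $T\Delta^\sigma$, for $\sigma$ in $B$, and one further object $E$. Its morphisms are all morphisms of $P$-objects, except that the endomorphisms of $E$ are restricted to $M$. We have functors
$$B\longrightarrow\mathcal C\longleftarrow M,$$
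the first sending $\sigma$ to $T\Delta^\sigma$. As in [AM, Proposition 4.13], we show that both are aspherical.

Let $F$ be an object of $\mathcal C$. By freeness, $B/F\cong\Delta_{\le N}/F$. This category is aspherical by Lemma 6.2 and (T3). Next, $F$ is a retract of $E$ in $\mathcal C$, so $M/F$ is a retract of $M/E$. The latter has a terminal object, so $M/F$ is aspherical too.

By (T1), the categories $B$ and $M$ have the same homotopy type. By Lemma 6.2 and (T3), it is that of $Y$.

It remains to prove aperiodicity. A nonidentity element of $M$ has the form $\beta\alpha$, with $\alpha\colon E\to T\Delta^\sigma$ and $\beta\colon T\Delta^\sigma\to E$. Since $(\beta\alpha)^{r+1}=\beta(\alpha\beta)^r\alpha$, it suffices to show that the powers of any endomorphism $f$ of $T\Delta^\sigma$ are eventually constant.

Such an $f$ is determined by a simplex of $T\Delta^\sigma$. If this simplex lies in $\Delta^\sigma$, then $f$ is induced by a monotone self-map of a finite chain, whose powers are eventually constant. Otherwise it lies in one copy of $P$. Then $f$ has image in that copy and is the identity on it, so $f^2=f$. ∎

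**Theorem 6.6.** *For a finite CW complex $X$, the following conditions are equivalent:*

(a) *$X$ is simply connected;*

(b) *$X$ is homotopy equivalent to the classifying space of a finite aperiodic monoid;*

(c) *$X$ is homotopy equivalent to the classifying space of a finite monoid.*

*Proof.* Lemma 6.1 and Proposition 6.5 show that (a) implies (b), and (b) implies (c).

Suppose that $X\simeq BM$ with $M$ finite. In particular, $X$ is connected. Let $e$ be an idempotent in the minimal ideal of $M$, so that $G=eMe$ is a finite group. Using fat realizations, the semigroup homomorphism $G\to M$ induces a pointed map $BG\to BM$.

The group $\pi_1(BM)$ is generated by classes $[m]$ satisfying $[mm']=[m][m']$. Hence $[e]=1$ and $[m]=[eme]$, so $BG\to BM$ is surjective on $\pi_1$. By Miller's theorem [Mi], every pointed map from the classifying space of a finite group to a connected finite-dimensional CW complex is null-homotopic. Therefore $\pi_1(X)$ is trivial. ∎

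## References

[ACCRS] S. Awodey, E. Cavallo, T. Coquand, E. Riehl and C. Sattler, *The equivariant model structure on cartesian cubical sets*, arXiv:2406.18497.

[AM] D. Ara and G. Maltsiniotis, *Comparaison des nerfs $n$-catégoriques*, arXiv:2010.00266.

[BM] U. Buchholtz and E. Morehouse, *Varieties of cubical sets*, RAMiCS 2017.

[CCHM] C. Cohen, T. Coquand, S. Huber and A. Mörtberg, *Cubical type theory: a constructive interpretation of the univalence axiom*, TYPES 2015.

[Ci] D.-C. Cisinski, *Les préfaisceaux comme modèles des types d'homotopie*, Astérisque 308, 2006.

[CS1] E. Cavallo and C. Sattler, *Relative elegance and cartesian cubes with one connection*, arXiv:2211.14801.

[CS2] E. Cavallo and C. Sattler, *Eliminating reversals from cubical type theories*, preprint.

[Fi] Z. Fiedorowicz, *A counterexample to a group completion conjecture of J. C. Moore*, Algebr. Geom. Topol. 2 (2002), 33–35.

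[Hi] P. S. Hirschhorn, *Model categories and their localizations*, American Mathematical Society, 2003.

[Il] L. Illusie, *Complexe cotangent et déformations II*, Lecture Notes in Math. 283, 1972.

[LOPS] D. R. Licata, I. Orton, A. M. Pitts and B. Spitters, *Internal universes in models of homotopy type theory*, FSCD 2018.

[McD] D. McDuff, *On the classifying spaces of discrete monoids*, Topology 18 (1979), 313–320.

[Mi] H. Miller, *The Sullivan conjecture on maps from classifying spaces*, Ann. of Math. 120 (1984), 39–87.

[OP] I. Orton and A. M. Pitts, *Axioms for modelling cubical type theory in a topos*, Log. Methods Comput. Sci. 14 (2018).

[Sa1] C. Sattler, *The equivalence extension property and model structures*, arXiv:1704.06911.

[Sa2] C. Sattler, *Idempotent completion of cubes in posets*, arXiv:1805.04126.

[St] B. Steinberg, *The homology of completely simple semigroups*, preprint, 2024.

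[SW] T. Streicher and J. Weinberger, *Simplicial sets inside cubical sets*, Theory Appl. Categ. 37 (2021).
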